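# Savin's theorem for non-local phase transitions with general kernels

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the entire minimizers of the non-local phase transition energy of Alberti and Bellettini, for integrable kernels with a finite moment of some order greater than one. For radial kernels, minimizers are one-dimensional when $N\le7$, and monotone solutions with limits $\pm1$ are one-dimensional when $N\le 8$. Both bounds are optimal in this class. For a large class of anisotropic kernels the same holds when $N\le3$ and $N\le4$. The kernel need not be smooth, homogeneous or compactly supported, and the profile may be discontinuous. We deduce the corresponding theorems for Lévy operators and for non-local minimal surfaces with integrable kernels.

## 1. Introduction

Let $N\ge2$, and let $J\ge0$ be an even function on $\mathbb R^N$ with
$$\int J=1,\qquad \int J(h)|h|^{1+\beta}\,dh<\infty\quad\text{for some }\beta\in(0,1].$$
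For measurable $u:\mathbb R^N\to[-1,1]$ set
$$E(u;\Omega)=\int_\Omega W(u)+\frac14\iint_{\mathbb R^{2N}\setminus(\Omega^c)^2}J(x-y)\,(u(x)-u(y))^2\,dx\,dy. \tag{1.1}$$
We always assume one of the following.

- **(A)** $W\in C^2([-1,1])$, $W>0$ on $(-1,1)$, $W(\pm1)=W'(\pm1)=0$ and $W''(\pm1)>0$.
- **(B)** $W(s)=\frac12(1-s^2)$ and $J>0$ a.e.

This is the energy of Alberti and Bellettini [1, 2]. It arises from Ising systems with Kac potentials, and it is the fluid part of the surfactant model of Cicalese and Heilmann [15]. Those papers compute the effective surface tension, and [1] shows that planar transitions are optimal. We ask whether *every* optimal transition is planar. This is the non-local form of De Giorgi's conjecture.

We call $u$ a *minimizer* if $E(u;\Omega)\le E(u';\Omega)$ whenever $\Omega$ is bounded and $u'=u$ outside $\Omega$. A *profile* is a nondecreasing function $U$ on $\mathbb R$ with $U(\pm\infty)=\pm1$. We call $u$ *planar* if $u\equiv\pm1$, or if $u(x)=U(x\cdot\nu)$ a.e. for a profile $U$ and a unit vector $\nu$.

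Write $\chi_F=1_F-1_{F^c}$ and
$$\omega_u(x,R)=\min_{H\text{ half-space}}R^{-N}\int_{B_R(x)}|u-\chi_H|.$$
We call $u$ *asymptotically flat* if $\liminf_{R\to\infty}\omega_u(0,R)=0$.

Minimizers satisfy
$$u\in\Phi(J*u)\ \text{ a.e.},\qquad \Phi(c):=\operatorname*{argmin}_{|s|\le1}\Big[W(s)+\tfrac12(s-c)^2\Big]. \tag{1.2}$$
In case (A) with $W''\ge-1$, this is equivalent to $J*u-u=W'(u)$. The Kac equation $m=\tanh(\lambda J*m)$ with $\lambda>1$ is an example, after rescaling $m$. A *layer solution* is a solution of (1.2) such that $u(x',\cdot)$ is a profile for a.e. $x'\in\mathbb R^{N-1}$.

### Previous results

For the Laplacian, Savin [29] proved that minimizers are planar for $N\le7$ and that layer solutions are planar for $N\le8$. Wang [34] gave another proof. These dimensions are sharp [17, 26]. Recent preprints remove the assumption on the limits [12, 25, 28] and treat local anisotropic equations in $\mathbb R^4$ [13].

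For non-local operators, such results were known under special structure. Savin [30] treated $(-\Delta)^s$ with $s\ge\frac12$, using the local extension problem. Dipierro, Serra and Valdinoci [19] treated homogeneous kernels of order $2s<1$.

For general kernels the known results are two-dimensional: see Hamel, Ros-Oton, Sire and Valdinoci [24] and Bucur [9]. For non-local perimeters with general kernels, Cinti, Serra and Valdinoci [16] proved flatness of minimizers for $N=2$, and for $N=3$ when the kernel has compact support. To my knowledge, the minimizers of (1.1) for a general kernel had not been classified in any dimension $N\ge3$.

### New results

We consider two classes of kernels.

- **(R)** $J$ is radial. Put $N_*=7$.
- **(G)** $J\ge c>0$ near the origin, and $J\le\bar J$ for some radial $\bar J$ with $\int\bar J(h)|h|\,dh<\infty$. Put $N_*=3$.

**Theorem 1.** *Assume (R) or (G).*

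1. *In every dimension, asymptotically flat minimizers are planar.*
2. *If $N\le N_*$, every minimizer is planar.*
3. *If $N\le N_*+1$, every layer solution is planar.*

By a duality, Theorem 1 also covers local and singular operators. Let
$$Lv=a\Delta v+\mathrm{p.v.}\!\int K(h)\,(v(\cdot+h)-v)\,dh,$$
where $a\ge0$, $K\ge0$ is even, $\int K\min(|h|^2,|h|^{1+\beta})<\infty$, and either $a>0$ or $K\notin L^1$. The energy of $L$ is (1.1) with $K$ in place of $J$, plus $\frac a2\int_\Omega|\nabla v|^2$.

**Corollary 2.** *Let $W$ satisfy (A). Suppose that $K$ is radial, with $N_*=7$, or that $c|h|^{-N-2s}\le K\le C|h|^{-N-2s}$ for some $s\in(\frac12,1)$, with $N_*=3$. Then the three statements of Theorem 1 hold for the minimizers and layer solutions of $Lv=W'(v)$.*

This contains Savin's theorems for $\Delta$ and for $(-\Delta)^s$ with $s>\frac12$. It also covers $\Delta-(-\Delta)^s$ with $s>\frac12$, truncated and tempered fractional Laplacians of every order, and rough anisotropic kernels. For $L=\Delta$ the duality turns the examples of [26, 17] into examples for (1.1). Hence the bounds $7$ and $8$ cannot be improved in the class (R).

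**Corollary 3.** *Let $J>0$ a.e. satisfy (R) or (G), and let $N\le N_*$. A set that minimizes the $J$-perimeter $\frac12E(\chi_F;\Omega)$ in every bounded $\Omega$ is a half-space, $\emptyset$ or $\mathbb R^N$. In particular, this holds for the Gaussian kernel when $N\le7$.*

Section 8 gives the consequence for the surfactant model of [15]. We do not treat $\beta=0$, degenerate wells, or monotone solutions without the limits $\pm1$.

### Method

We use no extension problem, monotonicity formula or Harnack inequality for level sets. The proof has three steps.

- A pointwise calibration shows that on every ball of radius $R$, a minimizer is $R^{-\alpha}$-close to an almost minimal set (Theorem 4.3).
- These errors are summable over dyadic scales. Regularity theory for the limit problem then prevents the approximate tangent plane from rotating.
- Once the direction is fixed, the sliding method gives exact symmetry.

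The second step follows the idea of large-scale regularity in homogenization [4, 5]. The third adapts the proofs of Gibbons' conjecture [6, 7, 20]. The calibrations are in the spirit of [1, 3, 10].

## 2. Preliminaries

Constants $c,C>0$ depend only on $N,J,W$. We set $\operatorname{sgn}0=1$ and write
$$\bar u=\operatorname{sgn}u,\qquad v=J*u,\qquad \delta_hu=u(\cdot+h)-u,\qquad e_u=W(u)+\frac14\int J(h)(\delta_hu)^2dh.$$
The function $v$ is uniformly continuous, and $(1-|s|)^2\le CW(s)$. Also
$$J*J\ge c\quad\text{on some ball }B_{2r_0}, \tag{2.1}$$
because $(J\wedge1)*(J\wedge1)$ is continuous and positive at $0$.

Let $G(s)=W(s)+s^2/2$. If $d=u'-u$ vanishes outside a bounded set $\Omega$, then
$$E(u';\Omega)-E(u;\Omega)=\int\big[G(u')-G(u)-dv\big]-\frac12\int d\,(J*d). \tag{2.2}$$

**Lemma 2.1.** *A minimizer satisfies (1.2), and $\int_{B_R(x)}e_u\le CR^{N-1}$ for all $x$ and $R$.*

*Proof.* Suppose (1.2) fails. Then there are $s\in[-1,1]$, $\varepsilon>0$ and bounded sets $A$ of arbitrarily small positive measure on which $G(s)-sv<G(u)-uv-\varepsilon$. Take $d=(s-u)1_A$ in (2.2). The last term is $o(|A|)$, so the energy decreases, a contradiction.

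Replacing $u$ by $1$ in $B=B_R(x)$ gives $\int_Be_u\le E(u;B)\le2\iint_{B\times B^c}J\le CR^{N-1}$. ∎

The map $\Phi$ is monotone: if $c<c'$, $s\in\Phi(c)$ and $s'\in\Phi(c')$, then $s\le s'$. In case (A), if $|c|\le1$ and $s\in\Phi(c)$, then $c=s+W'(s)$. Comparison with the nearest well also gives $|s-c|\le1-|c|$. In case (B), $\Phi(c)=\{\operatorname{sgn}c\}$ for $c\neq0$.

In both cases we can therefore fix $\delta\in(0,\frac14)$ and $\kappa<1$ such that $\Phi$ is single-valued and $\kappa$-Lipschitz on each of the intervals $I_\pm=\pm[1-2\delta,1]$.

**Lemma 2.2.** *Let $u,u'$ solve (1.2), and let $v'=J*u'$. Suppose that whenever $v(x)\ge v'(x)$, these two values lie in the same interval $I_\pm$. Then $u\le u'$ a.e.*

*Proof.* Let $M=\|(u-u')_+\|_\infty$, so that $v-v'\le M$. Where $v<v'$ we have $u\le u'$. Elsewhere $u-u'\le\kappa M$. Thus $M\le\kappa M$. ∎

**Lemma 2.3.** *For every $u$, every measurable set $A$ and every $h$,*
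$$\int_A|\delta_h\bar u|\le C(1+|h|)\sup_z\int_{A+z}e_u.$$

*Proof.* Let $D=\int J(k)|\delta_k\bar u|\,dk$. Since $|\delta_k\bar u|=\frac12|\delta_k\bar u|^2$ and $|u-\bar u|^2\le CW(u)$, we have $D\le C(e_u+J*e_u)$. By (2.1) and the triangle inequality,
$$\int_{B_{2r_0}(x)}|\bar u(y)-\bar u(x)|\,dy\le C\tilde D(x),\qquad \tilde D:=D+J*D.$$
For $|h|\le r_0$, averaging over $y\in B_{r_0}(x)$ gives $|\delta_h\bar u(x)|\le C(\tilde D(x)+\tilde D(x+h))$. Integrate this over $A$. For general $h$, split $h$ into steps of length at most $r_0$. ∎

## 3. The surface tension and its calibration

For $p\in\mathbb R^N$ and a profile $U$, let
$$I(p,U)=\int_{\mathbb R}\Big[W(U(z))+\frac14\int J(h)\big(U(z+p\cdot h)-U(z)\big)^2dh\Big]dz,\qquad \sigma(p)=\inf_UI(p,U).$$
The function $\sigma$ is even, and it is positively $1$-homogeneous by scaling. Testing with $\operatorname{sgn}$ gives $\sigma(p)\le C|p|$.

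By Helly's theorem and Fatou's lemma, the infimum is attained at a profile $U_p$ with $zU_p(z)\ge0$. We take $U_0=\operatorname{sgn}$. It follows that $\sigma(p)>0$ for $p\ne0$, and that
$$\int(U_p-\operatorname{sgn})^2\le C\int W(U_p)\le C|p|. \tag{3.1}$$

Let $p\neq0$, and let $Z_p:(-1,1)\to\mathbb R$ be the generalized inverse of $U_p$. On $\mathcal T=\{(s,t):-1<s<t<1\}$ put $d_p(s,t)=Z_p(t)-Z_p(s)$. Let $\mathfrak m$ be the measure $J(h)\,dh\,ds\,dt$ on $\mathbb R^N\times\mathcal T$, and define
$$\Theta_p=1_{\{p\cdot h>d_p(s,t)\}},\qquad \xi(p)=\int h\,\Theta_p\,d\mathfrak m.$$
For $a,b\in[-1,1]$ we have
$$\tfrac12(b-a)_+^2=|\{(s,t)\in\mathcal T:\ a\le s,\ t\le b\}|. \tag{3.2}$$
Fubini's theorem and the evenness of $J$ therefore give
$$I(q,U_p)=\int W(U_p)+\int(q\cdot h-d_p)_+\,d\mathfrak m. \tag{3.3}$$

**Lemma 3.1.** *We have $\xi(p)\cdot p=\sigma(p)$, and*
$$W(a)\ge\int\Theta_p\,1_{\{s<a<t\}}\,d\mathfrak m\qquad\text{for all }a\in[-1,1]. \tag{3.4}$$

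*Proof.* The function $\lambda\mapsto I(\lambda p,U_p)-\lambda\sigma(p)$ is nonnegative and vanishes at $\lambda=1$. Since hyperplanes are null sets, (3.3) shows that its derivative there is $\xi(p)\cdot p-\sigma(p)$.

For $|a|<1$, insert into $U_p$ a plateau of height $a$ and length $\varepsilon$. This adds $\varepsilon W(a)$ to the first term of (3.3), and it adds $\varepsilon1_{\{s<a<t\}}$ to $d_p$. The right derivative of the energy at $\varepsilon=0$ is nonnegative, which is (3.4). The case $a=\pm1$ is trivial. ∎

We call $\sigma$ *elliptic* if $\sigma-c|\cdot|$ and $C|\cdot|-\sigma$ are convex for some $c,C>0$. Then $\sigma$ is $C^{1,1}$ away from the origin and uniformly convex in tangential directions.

**Proposition 3.2.** *The function $\sigma$ is a norm. Under (R) it is a multiple of the Euclidean norm. Under (G) it is elliptic.*

*Proof.* Put $\mathsf D(a,b)=b_+-b\,1_{\{a>0\}}\ge0$, and let $p,q\ne0$. Taking $a=U_q(z)$ in (3.4) and integrating in $z$ gives $\int W(U_q)\ge\int\Theta_pd_q\,d\mathfrak m$. Equality holds for $q=p$, by (3.3) and Lemma 3.1. Since $I(q,U_q)=\sigma(q)\le I(q,U_p)$, we obtain
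$$\int\mathsf D(p\cdot h-d_p,\ q\cdot h-d_q)\,d\mathfrak m\ \le\ \sigma(q)-\xi(p)\cdot q\ \le\ \int\mathsf D(p\cdot h-d_p,\ q\cdot h-d_p)\,d\mathfrak m. \tag{3.5}$$
Thus $\sigma(q)=\sup_p\xi(p)\cdot q$ is convex, and so it is a norm. The claim under (R) is clear.

Assume (G), and let $|p|=|q|=1$. For $d\ge0$, radial symmetry gives
$$\int\bar J(h)\,\mathsf D(p\cdot h-d,\ q\cdot h-d)\,dh=(1-p\cdot q)\int_{\{h_1>d\}}\bar J(h)h_1\,dh.$$
So the right side of (3.5) is at most $C(1-p\cdot q)$.

For the left side, let $J\ge c$ on $B_{2r_1}$. By (3.1), $Z_p(\frac12)-Z_p(-\frac12)\le C$. Hence the set $\{d_p\le r_1\}\subset\mathcal T$ has measure at least $c$. Fix $(s,t)$ in this set. Pair the points $h=d_pp\pm k$, where $|k|<r_1$ and $p\cdot k>0$. With $c_0=d_p\,p\cdot q-d_q$, the two values of $\mathsf D$ add up to
$$(c_0+q\cdot k)_-+(c_0-q\cdot k)_+\ge2(q\cdot k)_-.$$
The integral of $(q\cdot k)_-$ over these $k$ equals $c(1-p\cdot q)$.

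By homogeneity, for $|p|=1$ and all $q$,
$$c(|q|-p\cdot q)\le\sigma(q)-\xi(p)\cdot q\le C(|q|-p\cdot q),$$
with equality when $q\in\mathbb R_+p$. So $\sigma-c|\cdot|$ and $C|\cdot|-\sigma$ are suprema of linear functions. ∎

## 4. A quantitative sharp-interface limit

Let $\mu=\beta/2$. Let $\varphi_r=r^{-N}\varphi(\cdot/r)$ be a standard even mollifier supported in $B_r$.

**Lemma 4.1 (lower bound).** *If $u$ is a minimizer and $r\ge1$, then everywhere in $\mathbb R^N$,*
$$\tfrac12\sigma\big(\nabla(\varphi_r*u)\big)\le\varphi_r*e_u+Cr^{-1-\mu}.$$

*Proof.* Fix $x_0$, and put $\eta=\varphi_r(x_0-\cdot)$ and $p=\nabla(\varphi_r*u)(x_0)=-\int u\nabla\eta$. We may assume $p\ne0$. Define
$$\Psi_h(a)=\iint_{\mathcal T}\Theta_p(h,s,t)\,1_{\{t\le a\}}\,ds\,dt.$$
This function is $2$-Lipschitz and vanishes at $-1$. Hence
$$\big|\Psi_h(a)-\tfrac{1+a}2\Psi_h(1)\big|\le C(1-|a|). \tag{4.1}$$

For $(s,t)\in\mathcal T$ and $a,b\in[-1,1]$,
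$$1_{\{t\le b\}}-1_{\{t\le a\}}\le1_{\{s<a<t\}}+1_{\{a\le s,\ t\le b\}}.$$
Take $a=u(x)$ and $b=u(x+h)$, and integrate against $\Theta_p\,d\mathfrak m$. By (3.4) and (3.2),
$$\int J(h)\big[\Psi_h(u(x+h))-\Psi_h(u(x))\big]dh\le W(u(x))+\frac12\int J(h)\,(\delta_hu(x))_+^2\,dh.$$
Multiply by $\eta(x)$, integrate, and change variables:
$$\iint J(h)\,\Psi_h(u)\,\delta_{-h}\eta\ dx\,dh\le\int\eta\,e_u-\frac14\iint J(h)\,(\delta_hu)_+^2\,\delta_h\eta\ dx\,dh.$$

We have $\|\delta_h\eta-h\cdot\nabla\eta\|_{L^1}\le C(|h|/r)^{1+\beta}$. So we may replace $\delta_{\pm h}\eta$ by $\pm h\cdot\nabla\eta$ at a cost of $Cr^{-1-\beta}$. Using (4.1) and $\int J(h)h\Psi_h(1)\,dh=\xi(p)$, we get
$$\tfrac12\xi(p)\cdot p\le\int\eta\,e_u+C\int|\nabla\eta|\Big[(1-|u|)+\int J(h)|h|(\delta_hu)^2dh\Big]dx+Cr^{-1-\beta}.$$
By Hölder's inequality, the bracket is at most $C(e_u^{1/2}+e_u^{\beta/(1+\beta)})\le Ce_u^\mu$. By Jensen's inequality and Lemma 2.1,
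$$\int|\nabla\eta|\,e_u^\mu\le \frac Cr\Big(r^{-N}\int_{B_r(x_0)}e_u\Big)^\mu\le Cr^{-1-\mu}.$$
Since $\xi(p)\cdot p=\sigma(p)$, the lemma follows. ∎

Write $\langle\,\cdot\,\rangle=\frac12\int_{-1}^1\cdot\;ds$.

**Lemma 4.2 (upper bound).** *Let $1\le r\le R$, and let $g=\varphi_r*\chi_F$ for a measurable set $F$. There are functions $w_s:\mathbb R^N\to[-1,1]$, for $|s|<1$, such that*
$$\big\langle|w_s-\operatorname{sgn}(g-s)|^2\big\rangle\le C/r\quad\text{everywhere}, \tag{4.2}$$
$$\int_{B_{3R}}\Big(\langle e_{w_s}\rangle-\tfrac12\sigma(\nabla g)\Big)_+\le CR^Nr^{-1-\mu}. \tag{4.3}$$

*Proof.* We have $|\nabla g|\le C/r$ and $|D^2g|\le C/r^2$. Tile $\mathbb R^N$ by cubes $Q$ of side $\sqrt r$. Let $g_Q$ be the affine Taylor polynomial of $g$ at the centre of $Q$, and let $p_Q=\nabla g_Q$. On $Q$ we have $|g-g_Q|\le C/r$ and $|\nabla g-p_Q|\le Cr^{-3/2}$. Set
$$w_s=U_{p_Q}(g_Q-s)\quad\text{on }Q.$$
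Then (4.2) follows from (3.1). In turn, (4.2) gives $\langle(\delta_hw_s)^2\rangle\le C(1+|h|)/r$.

For $x\in Q$, separate the interactions inside $Q$ from the others:
$$\langle e_{w_s}(x)\rangle\le\tfrac12I(p_Q,U_{p_Q})+\frac Cr\int J(h)(1+|h|)\,1_{\{x+h\notin Q\}}\,dh.$$
The first term is at most $\frac12\sigma(\nabla g(x))+Cr^{-3/2}$. The fraction of points $x\in Q$ with $x+h\notin Q$ is at most $C(|h|/\sqrt r)^\beta$. So the mean of the second term over $Q$ is at most $Cr^{-1-\mu}$. Summing over the cubes that meet $B_{3R}$ gives (4.3). ∎

Let $P_\sigma(F;B)=\int_{B\cap\partial^*F}\sigma(\nu_F)\,d\mathcal H^{N-1}$. A set $F$ is *$\Lambda$-minimal* in a ball $B$ if
$$P_\sigma(F;B)\le P_\sigma(F';B)+\Lambda|F\triangle F'|\qquad\text{whenever }F\triangle F'\Subset B.$$

**Theorem 4.3.** *Let $\alpha=\beta/(16+4\beta)$. For every minimizer $u$ and every ball $B_R(x)$ with $R\ge C$, there is a set $F$ that is $R^{-1-\alpha}$-minimal in $B_R(x)$ and satisfies*
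$$\int_{B_R(x)}|u-\chi_F|\le CR^{N-\alpha}.$$

*Proof.* Take $x=0$. Put $\gamma=4\alpha=\mu/(2+\mu)$, $r=R^{1-\gamma}$ and $\varepsilon=R^{-\gamma/2}$. Then
$$r/R=Rr^{-1-\mu}=\varepsilon^2,\qquad R^{-1/2}\le r^{-1/2}\le\varepsilon^2.$$
We take $R$ so large that $\varepsilon<1/2$. Let $f=\varphi_r*u$. Lemmas 2.1 and 2.3 and the Cauchy–Schwarz inequality give
$$\int_{B_{5R}}|u-\bar u|+|f-\bar u|\le C(R^{N-1/2}+rR^{N-1})\le C\varepsilon^2R^N. \tag{4.4}$$
Define
$$\zeta=\frac1R\int_{2R}^{3R}1_{B_t}\,dt,\qquad \mathcal E=\int\zeta e_u\le CR^{N-1},\qquad \mathcal P(F)=\int_{\partial^*F}(\varphi_r*\zeta)\,\sigma(\nu_F)\,d\mathcal H^{N-1}.$$

*Step 1: a good level set.* We have $|\varphi_r*\varphi_r*\zeta-\zeta|\le2r/R$. The coarea formula and Lemma 4.1 therefore give
$$\big\langle\mathcal P(\{f>s\})\big\rangle=\frac12\int(\varphi_r*\zeta)\,\sigma(\nabla f)\le\mathcal E+C\varepsilon^2R^{N-1}.$$
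So for some $|s|<1-\varepsilon$, the set $F_0=\{f>s\}$ has locally finite perimeter and
$$\mathcal P(F_0)\le\mathcal E+C\varepsilon R^{N-1},\qquad \int_{B_{5R}}|\chi_{F_0}-u|\le C\varepsilon R^N. \tag{4.5}$$
The second bound follows from (4.4), because $|\chi_{F_0}-\bar u|\le2|f-\bar u|/\varepsilon$.

*Step 2: competitors.* Let $F$ have locally finite perimeter, with $F\triangle F_0\subset B_R$. We claim that
$$\mathcal E\le\mathcal P(F)+C\varepsilon R^{N-1}. \tag{4.6}$$
Take $g$ and $w_s$ from Lemma 4.2. Convexity of $\sigma$ gives $\frac12\int\zeta\sigma(\nabla g)\le\mathcal P(F)$. Hence
$$\int\zeta\langle e_{w_s}\rangle\le\mathcal P(F)+C\varepsilon^2R^{N-1}. \tag{4.7}$$
On $A=B_{4R}\setminus B_{3R/2}$ we have $g=\varphi_r*\chi_{F_0}$. Moreover $\langle|\operatorname{sgn}(g-s)-\bar u|\rangle=|g-\bar u|$. So (4.2), (4.4) and (4.5) give
$$\int_A\langle|w_s-u|\rangle\le C\varepsilon R^N. \tag{4.8}$$

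Compare $u$ with the function equal to $w=w_s$ in $B_t$ and to $u$ outside $B_t$. This gives
$$\int_{B_t}(e_u-e_w)\le\frac14\iint_{B_t\times B_t^c}J(x-y)\big[2(w(x)-u(y))^2-(w(x)-w(y))^2-(u(x)-u(y))^2\big].$$
The bracket is at most $4|w-u|(x)+4|w-u|(y)$.

Now average over $s$ and over $t\in(2R,3R)$. A pair $(x,y)$ is counted with weight at most $\min(1,|x-y|/R)$. If it is counted and $|x-y|\le R/2$, then $x,y\in A$. By (4.8), such pairs contribute at most $C\varepsilon R^{N-1}$. The other pairs contribute at most $CR^N\int_{|h|>R/2}J\le CR^{N-1-\beta}$. Together with (4.7), this proves (4.6).

*Step 3: penalization.* As in Ekeland's principle, let $F$ minimize $\mathcal P(F)+R^{-1-\alpha}|F\triangle F_0|$ subject to $F\triangle F_0\subset B_R$. Since $\varphi_r*\zeta=1$ near $\overline B_R$, a minimizer exists, and it is $R^{-1-\alpha}$-minimal in $B_R$. By (4.5) and (4.6),
$$R^{-1-\alpha}|F\triangle F_0|\le\mathcal P(F_0)-\mathcal P(F)\le C\varepsilon R^{N-1}.$$
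Since $\varepsilon=R^{-2\alpha}$, the theorem follows from (4.5). ∎

## 5. Flatness at all large scales

From now on we assume (R) or (G), so $\sigma$ is elliptic. We write $\partial F$ for the support of the perimeter measure. A point of $\partial F$ is *regular* if $\partial F$ is a $C^1$ hypersurface near it. We use the following known facts.

**(K1) Density and compactness** [18, 27]. If $F$ is $1$-minimal in $B_1$, then $F$ and $F^c$ each occupy a fixed fraction of every small ball centred on $\partial F\cap B_{1/2}$. Sequences of $\Lambda_k$-minimal sets with $\Lambda_k\to0$ are precompact in $L^1_{\rm loc}$, and their limits are $0$-minimal.

**(K2) $\varepsilon$-regularity.** Let $F$ be $\Lambda$-minimal in $B_1$, with $\Lambda+|(F\triangle\{x_N>0\})\cap B_1|$ sufficiently small. Then in $B_{1/2}$ the set $F$ is the epigraph of a function with small $C^1$ norm. See [27] for the Euclidean norm and Figalli [21] for elliptic $C^{1,1}$ integrands.

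**(K3) Estimates for graphs.** Suppose the epigraph of a Lipschitz function $\psi$ over a ball $D\subset\mathbb R^{N-1}$ is $\Lambda$-minimal. Then $|\operatorname{div}\mathbf a(\nabla\psi)|\le\Lambda$, where $\mathbf a(p)=\nabla_p[\sigma(-p,1)]$. So $\psi$ and its difference quotients solve linear uniformly elliptic equations in divergence form. The De Giorgi–Nash–Moser theory [23, Ch. 8] gives, for some $\gamma_0>0$,
$$\|\psi\|_{C^{1,\gamma_0}(\frac12D)}\le C(\|\psi\|_{L^1(D)}+\Lambda).$$
Here the constants also depend on $D$ and on the Lipschitz bound.

**(K4) Singular sets.** For a $0$-minimal set in $\mathbb R^n$, the singular set is empty if $n\le N_*$, and it is $\mathcal H^1$-null if $n=N_*+1$. See [27] for the Euclidean norm. For smooth elliptic norms this is due to Schoen, Simon and Almgren [32], and for $C^{1,1}$ norms to Figalli [21].

Write $\omega_F(r)=\omega_{\chi_F}(0,r)$.

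**Lemma 5.1.** *There are $\varepsilon_0>0$ and $\theta\in(0,\frac1{20})$ with the following property. If $F$ is $\Lambda$-minimal in $B_1$ and $\omega_F(1)+\Lambda\le\varepsilon_0$, then $\omega_F(\theta)\le\frac12(\omega_F(1)+\Lambda)$.*

*Proof.* Let $H$ attain $\omega_F(1)$. If $\partial H$ misses $B_{1/10}$, then $\chi_F$ is constant in $B_{1/20}$ by (K1), so $\omega_F(\theta)=0$.

Otherwise, apply (K2) in $B_{9/10}(z)$ with $z\in\partial H\cap B_{1/10}$. In $B_{1/3}$, the boundary $\partial F$ is then the graph over $\partial H$ of a function $\psi$ with small $C^1$ norm and $\|\psi\|_{L^1}\le\omega_F(1)$. Comparing the graph with a tangent plane and using (K3), we get $\omega_F(\theta)\le C\theta^{\gamma_0}(\omega_F(1)+\Lambda)$. Choose $\theta$ small. ∎

**Proposition 5.2.** *An asymptotically flat minimizer satisfies*
$$\omega_u(x,R)\le CR^{-\alpha}\qquad\text{for all }x\in\mathbb R^N\text{ and }R\ge1. \tag{5.1}$$

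*Proof.* Rescale the set of Theorem 4.3 to the unit ball, where it is $R^{-\alpha}$-minimal, and apply Lemma 5.1. For a large constant $R_0$, we obtain
$$R\ge R_0,\quad \omega_u(x,R)\le\frac{\varepsilon_0}2\quad\Longrightarrow\quad\omega_u(x,\theta R)\le\frac12\omega_u(x,R)+CR^{-\alpha}\le\frac{\varepsilon_0}2.$$
Fix $x$. Since $B_{R/2}(x)\subset B_R$ for large $R$, there are $R_k\to\infty$ with $\omega_u(x,R_k)\le\varepsilon_0/2$. By induction,
$$\omega_u(x,\theta^jR_k)\le2^{-j}\varepsilon_0+2C(\theta^jR_k)^{-\alpha}\qquad\text{as long as }\theta^jR_k\ge R_0.$$
Given $R\ge R_0$, choose $j$ with $R\le\theta^jR_k<R/\theta$, and let $k\to\infty$. Then $j\to\infty$, and (5.1) follows. The range $1\le R\le R_0$ is trivial. ∎

## 6. Proof of Theorem 1(1)

In this section $u$ is a minimizer satisfying (5.1). Let $H_{x,R}$ be a half-space attaining $\omega_u(x,R)$, with inner unit normal $\nu_{x,R}$. Put
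$$m_\pm(x,R)=R^{-N}\int_{B_R(x)}(1\mp u).$$
The first lemma replaces the density estimates of Caffarelli and Córdoba [11].

**Lemma 6.1.** *There is $\eta_0>0$ such that, if $R_k\to\infty$ and $m_\pm(x_k,R_k)\le\eta_0$, then $v(x_k)\to\pm1$.*

*Proof.* We treat $m=m_+$. Choose $\eta_0$ so that every half-space $H$ with $\int_{B_1}(1-\chi_H)\le2\eta_0$ contains $B_{1/2}$.

Let $R_1$ be a large constant. If $R\ge R_1$ and $m(x,R)\le\eta_0$, then (5.1) gives $H_{x,R}\supset B_{R/2}(x)$. Hence $m(x,R/2)\le CR^{-\alpha}\le\eta_0$. By iteration,
$$m(x,r)\le Cr^{-\alpha}\qquad\text{for }R_1\le r\le R/2. \tag{6.1}$$

Set
$$w=1-u,\qquad V(y,r)=\int_{B_r(y)}w^2,\qquad V^*(r)=\sup_z\limsup_{k\to\infty}V(x_k+z,r).$$
By (6.1), $m(x_k+z,R_k/4)\to0$ for each fixed $z$. So (6.1) also applies at $x_k+z$, and $V^*(r)\le Cr^{N-\alpha}$ for $r\ge R_1$. A covering argument gives $V^*(2r)\le CV^*(r)$.

Let $B=B_t(y)$ with $r<t<2r$, and let $\tilde u=1-w1_B$. Compare $u$ with the function equal to $1$ in $B$ and to $u$ outside. Expanding the squares gives
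$$\int_{\mathbb R^N}e_{\tilde u}\le\iint_{B\times B^c}J(x-x')\,w(x)w(x')\,dx\,dx'. \tag{6.2}$$
The set $A=\{\tilde u<0\}$ satisfies $|A|\le V(y,t)\le4|A|+C\int e_{\tilde u}$. Since $\int|A\cap(A+h)|\,dh=|A|^2$, there is $h$ with $|h|\le C|A|^{1/N}$ and $|A\cap(A+h)|\le|A|/2$. Lemma 2.3, applied to $\tilde u$ on all of $\mathbb R^N$, gives $|A|\le C(1+|A|^{1/N})\int e_{\tilde u}$. Therefore
$$V(y,r)\le C\big(1+V(y,2r)^{1/N}\big)\int e_{\tilde u}.$$
Insert (6.2), average over $t\in(r,2r)$, and use the Cauchy–Schwarz inequality:
$$V(y,r)\le\frac Cr\big(1+V(y,2r)^{1/N}\big)\int J(h)|h|\,V(y,2r)^{1/2}\,V(y+h,2r)^{1/2}\,dh.$$
Taking $y=x_k+z$ and applying the reverse Fatou lemma, we get $V^*(r)\le Cr^{-\alpha/N}V^*(r)$. Thus $V^*(r)=0$ for large $r$. So $u(x_k+\cdot)\to1$ in $L^2_{\rm loc}$, and $v(x_k)\to1$. ∎

Let $\Sigma=\{|v|\le1-\delta\}$. If $\Sigma$ is empty, then $v$ takes all its values in a single interval $I_\pm$, and Lemma 2.2 gives $u\equiv\pm1$. So assume $\Sigma\neq\emptyset$.

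**Lemma 6.2.** *There is a unit vector $\nu$ such that, for each unit vector $\tau$ with $\tau\cdot\nu>0$,*
$$v(x\pm t\tau)\to\pm1\quad\text{as }t\to\infty,\ \text{uniformly in }x\in\Sigma.$$

*Proof.* By Lemma 6.1 there is $R_2$ such that
$$m_\pm(x,R)\ge\eta_0\qquad\text{for }x\in\Sigma,\ R\ge R_2. \tag{6.3}$$
Increasing $R_2$, we deduce from (5.1) that $H_{x,R}$ and its complement each occupy a fixed fraction of $B_R(x)$. So some ball of radius $cR$ centred on $\partial H_{x,R}$ lies in $B_R(x)$. Consequently, for any half-space $H'$ with inner normal $\nu'$,
$$|(H_{x,R}\triangle H')\cap B_R(x)|\ge c\,|\nu_{x,R}-\nu'|\,R^N.$$
By (5.1) it follows that $|\nu_{x,R}-\nu_{y,R'}|\le CR^{-\alpha}$ whenever $B_R(x)\subset B_{R'}(y)$ and $R'\le2R$. Summing over dyadic radii, we find a single vector $\nu$ with
$$|\nu_{x,R}-\nu|\le CR^{-\alpha}\qquad\text{for all }x\in\Sigma,\ R\ge R_2.$$

Let $x_k\in\Sigma$ and $t_k\to\infty$. Along a subsequence, $u(x_k+t_k\,\cdot)\to\chi_H$ in $L^1(B_2)$, where $H=\{y\cdot\nu>c_0\}$ for some $c_0$. Applying (6.3) with radii $\varepsilon t_k$, for every $\varepsilon>0$, shows that $c_0=0$. Hence $m_\pm(x_k\pm t_k\tau,\varepsilon t_k)\to0$ for small $\varepsilon$. Lemma 6.1 concludes the proof. ∎

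We now slide. Fix $\tau$ as in Lemma 6.2, and write $u_t=u(\cdot+t\tau)$ and $v_t=v(\cdot+t\tau)$.

*Large translations.* Choose $T$ such that $\pm v(x\pm t\tau)>1-\delta$ for all $x\in\Sigma$ and $t\ge T$. Let $t\ge2T$ and $x\in\mathbb R^N$. If the segment $[x,x+t\tau]$ misses $\Sigma$, then $v(x)$ and $v_t(x)$ lie in the same interval $I_\pm$. If it meets $\Sigma$, then $v(x)<-1+\delta$ or $v_t(x)>1-\delta$. In every case the hypothesis of Lemma 2.2 holds, so $u\le u_t$.

*All translations.* Let
$$t_*=\inf\{t>0:\ u\le u_{t'}\text{ for all }t'\ge t\},$$
and suppose $t_*>0$. Then $d=u_{t_*}-u\ge0$, and $z=J*d=v_{t_*}-v\ge0$.

There are $t_k\to t_*$ for which $u\le u_{t_k}$ fails. By Lemma 2.2, there are points $x_k$ with
$$v_{t_k}(x_k)\le v(x_k)\le v_{t_*}(x_k),$$
such that the first two values do not lie in the same interval $I_\pm$. By uniform continuity, the outer two values differ by $o(1)$. Hence $z(x_k)\to0$, and $x_k\in\Sigma$ for large $k$.

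Along a subsequence, $z(x_k+\cdot)$ converges locally uniformly to some $z_\infty\ge0$ with $z_\infty(0)=0$. We claim that $z_\infty\equiv0$.

- In case (A), $v=u+W'(u)$ gives $z\le Cd$, and hence $J*z\le Cz$. So $J*J*z_\infty\le Cz_\infty$. By (2.1), the zero set of $z_\infty$ is open, so it is all of $\mathbb R^N$.
- In case (B), $z(x_k)\to0$ and $J>0$ a.e. give $d(x_k+\cdot)\to0$ in $L^1_{\rm loc}$. So $z_\infty\equiv0$.

It follows that, for every integer $n\ge1$,
$$v(x_k+nt_*\tau)-v(x_k)=\sum_{j=0}^{n-1}z(x_k+jt_*\tau)\to0\qquad\text{as }k\to\infty.$$
For large $n$ this contradicts Lemma 6.2. Thus $t_*=0$.

We have shown that $u\le u(\cdot+h)$ whenever $h\cdot\nu>0$. By continuity of translations, this also holds when $h\cdot\nu=0$. So $u$ is a nondecreasing function of $x\cdot\nu$, and its limits are $\pm1$ by Lemma 6.2. ∎

## 7. Proof of Theorem 1(2) and (3)

**Lemma 7.1.** *Layer solutions are minimizers.*

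*Proof.* Let $\Gamma$ be the convex envelope of $G$ on $[-1,1]$. Equation (1.2) says that $G(u)=\Gamma(u)$ and $v\in\partial\Gamma(u)$ a.e. For $|s|<1$ define
$$\psi_s(x')=\inf\{x_N:\ u(x',x_N)>s\},\qquad \ell(x,s)=x_N-\psi_s(x').$$
Suppose $\Gamma$ is differentiable at $s$. For a.e. $x'$, we have $v\ge\Gamma'(s)$ above $\psi_s(x')$ and $v\le\Gamma'(s)$ below it. By continuity, $v(x',\psi_s(x'))=\Gamma'(s)$.

Put $X=\operatorname{sgn}(\ell(y,t)-\ell(x,s))$. Up to a null set, $X$ is antisymmetric under $(x,s)\leftrightarrow(y,t)$. Also $\frac12\int_{-1}^1X\,dt=u(y-\ell(x,s)e_N)$ a.e. Hence
$$\frac12\iint J(y-x)\,X\,dt\,dy=v(x',\psi_s(x'))=\Gamma'(s). \tag{7.1}$$
For any $u'$ we have
$$2-2u'(x)u'(y)=\iint\big|1_{\{u'(y)>t\}}-1_{\{u'(x)>s\}}\big|\,ds\,dt\ge\iint X\big(1_{\{u'(y)>t\}}-1_{\{u'(x)>s\}}\big)\,ds\,dt,$$
with equality a.e. when $u'=u$.

Let $u'=u$ outside a bounded set $\Omega$. Subtract the relation for $u$ from the one for $u'$, and integrate against $\frac14J(x-y)$. Antisymmetry and (7.1) give
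$$-\frac12\iint J(x-y)\big(u'(x)u'(y)-u(x)u(y)\big)\ge-\int\big(\Gamma(u')-\Gamma(u)\big).$$
By (2.2), $E(u';\Omega)-E(u;\Omega)\ge\int_\Omega(G(u')-\Gamma(u'))\ge0$. ∎

The next lemma is classical for the Euclidean norm. For smooth elliptic norms the argument is essentially Simon's [33]. We include it because $\sigma$ is only known to be $C^{1,1}$.

**Lemma 7.2.** *Let $F$ be $0$-minimal in every ball of $\mathbb R^N$. Suppose that $N\le N_*$, or that $N=N_*+1$ and $\chi_F$ is nondecreasing in $x_N$. Then $F$ is a half-space, $\emptyset$ or $\mathbb R^N$.*

*Proof.* It suffices to show that all such sets have no singular points. Indeed, a blow-down limit $F_\infty$ of $F$ then satisfies $\omega_{F_\infty}(r)\to0$ as $r\to0$. So $\liminf_{R\to\infty}\omega_F(R)=0$, and iterating Lemma 5.1 with $\Lambda=0$ gives $\omega_F\equiv0$. By (K4), this settles the case $N\le N_*$.

Let $N=N_*+1$. The singular set $S$ satisfies $\mathcal H^1(S)=0$. The limits $F^\pm=\lim_{t\to\infty}(F\mp te_N)$ are cylinders over minimal sets in $\mathbb R^{N_*}$, so they are half-spaces or trivial. Also $F^-\subset F\subset F^+$. If $\partial F$ contains a vertical line, then by (K1) this line lies in both $\partial F^-$ and $\partial F^+$. In that case $F^-=F=F^+$, and we are done. So assume that $\partial F$ contains no vertical line.

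Let $Z$ be the set of regular points with a vertical tangent plane. Near a point of $Z$, write $\partial F$ as a graph over that plane. The vertical difference quotients of the graph have a sign. By Harnack's inequality, the vertical derivative vanishes near the point. Thus $Z$ is open and closed in the regular set, and it is locally a vertical cylinder.

If $Z\ne\emptyset$, then $\mathcal H^1(S)=0$ implies that some vertical line meets $Z$ and misses $S$. By connectedness this line lies in $Z$, a contradiction. So $Z=\emptyset$, and $\partial F$ contains no vertical segment.

By monotonicity, near any $x_0\in\partial F$ the set $F$ is therefore the epigraph of a continuous $BV$ function $\psi$. This function is $C^1$ outside the projection $S'$ of $S$, which is relatively closed and $\mathcal H^1$-null. Hence $\psi\in W^{1,1}$, and $\psi$ locally minimizes the strictly convex functional $\int\sigma(-\nabla\psi,1)$.

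Choose a small ball $D$ centred at $x_0'$ with $\partial D\cap S'=\emptyset$. For some $M$ and all small $h$, we have $\psi(\cdot+h)-M|h|\le\psi$ near $\partial D$. The comparison principle extends this inequality to $D$. So $\psi$ is Lipschitz in $D$, and $x_0$ is regular by (K3). ∎

Now let $u$ be as in part (2) or part (3) of Theorem 1. By Lemma 7.1, it is a minimizer in both cases. Take $R_k\to\infty$, and apply Theorem 4.3 in $B_{nR_k}$ for each $n\in\mathbb N$. By (K1) and a diagonal argument, a subsequence of $u(R_k\,\cdot)$ converges in $L^1_{\rm loc}$ to $\chi_F$, where $F$ is $0$-minimal in every ball. In part (3), $\chi_F$ is nondecreasing in $x_N$. By Lemma 7.2, $u$ is asymptotically flat, and part (1) applies. ∎

## 8. Consequences

### Proof of Corollary 2

The idea is to pass from $L$ to its resolvent kernel. Obtaining a convolution energy by eliminating an auxiliary field is a familiar device; see for example [8].

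*The dual kernel.* Multiply $L$ and $W$ by a small constant so that $|W''|\le\frac12$. Let $X_t$ be the Lévy process generated by $L$. It has densities $p_t$, and $X_1$ has a finite moment of order $1+\beta$ [31, Theorems 27.7 and 25.3]. Since $X_t$ is a martingale with stationary increments, $\|X_t\|_{1+\beta}\le(1+t)\|X_1\|_{1+\beta}$. So the kernel
$$J=\int_0^\infty e^{-t}p_t\,dt$$
of $(1-L)^{-1}$ satisfies our standing assumptions.

If $K$ is radial, so is $J$. In the other case, the heat kernel bounds of Chen and Kumagai [14], together with scaling, show that the densities of the jump part are comparable to those of $-(-\Delta)^s$. So $J$ is comparable to the resolvent kernel of $a\Delta-(-\Delta)^s$, and (G) holds.

*The dual potential.* The map $\pi(c)=c-W'(c)$ is an increasing $C^1$ diffeomorphism of $[-1,1]$. Put
$$\tilde W(s)=\max_{|c|\le1}\Big[W(c)-\tfrac12(s-c)^2\Big].$$
The maximum is attained at $c=\pi^{-1}(s)$. There $\tilde W'(s)=c-s$ and $\tilde W''(s)=W''(c)/(1-W''(c))>-1$. Since $\tilde W\ge W$ and $\tilde W(\pm1)=0$, the potential $\tilde W$ satisfies (A).

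*Solutions.* Let $Lv=W'(v)$ in distributions, and set $u=\pi(v)=(1-L)v$. For a test function $\phi$ we have $L\phi\in L^1$ and $J*(\phi-L\phi)=\phi$. Hence $v=J*u$, and so $J*u-u=\tilde W'(u)$. Thus layer solutions for $(L,W)$ give layer solutions for $(J,\tilde W)$. Moreover, $u$ is asymptotically flat, or planar, exactly when $v$ is.

*Minimizers.* Let $v$ be a minimizer for $(L,W)$, and extend $W$ by zero outside $[-1,1]$. By truncation, $v$ is also minimal without the constraint $|v|\le1$. So $Lv=W'(v)$, and
$$\frac12\mathcal Q(z)+\int\big[W(v+z)-W(v)-W'(v)z\big]\ge0\qquad\text{for all }z\in C_c^\infty, \tag{8.1}$$
where $\mathcal Q$ is the quadratic form of $-L$. By density, (8.1) holds for all $z\in L^2$ with $\mathcal Q(z)<\infty$.

Let $u+d$ be a competitor for $u$, and take $z=J*d$. Then $|v+z|\le1$ and $\mathcal Q(z)=\int z(d-z)$. By the definition of $\tilde W$,
$$W(v+z)-W(v)\le\tilde W(u+d)-\tilde W(u)+(d-z)(u-v)+\tfrac12(d-z)^2.$$
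Insert this into (8.1), and use $-W'(v)=u-v$:
$$\int\Big[\tilde W(u+d)-\tilde W(u)+d(u-v)+\tfrac12d\,(d-J*d)\Big]\ge0.$$
By (2.2), $u$ is a minimizer for $(J,\tilde W)$. Theorem 1 now gives all three statements. ∎

For $L=\Delta$ the kernel $J$ is radial. The same transformation, applied to the non-planar minimizers of [26] in $\mathbb R^8$ and to the non-planar layer solutions of [17] in $\mathbb R^9$, proves the sharpness claimed in the introduction.

### Proof of Corollary 3

Take $W$ as in (B), so that $G$ is constant. By (2.2), for fixed exterior values $E(\cdot\,;\Omega)$ is sequentially weak-$*$ continuous. Every $[-1,1]$-valued function on $\Omega$ is a weak-$*$ limit of $\pm1$-valued functions. So $\chi_F$ is a minimizer, and Theorem 1(2) applies. ∎

### The surfactant model

The energy density of [15], a non-local version of the model in [22], is
$$f_{u,\rho}=W(u)+\lambda\int J(h)(\delta_hu)^2dh+(\mathcal Du-\rho)^2,\qquad \mathcal Du=\lambda\int J(h)|\delta_hu|\,dh.$$
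Here $\lambda J$ is the kernel, with $\lambda>0$, and $\rho\ge0$ is the surfactant density.

Suppose that surfactant is exchanged freely with a reservoir. We then call a pair $(u,\rho)$ with $\rho\in L^\infty$ a *ground state* if $\int(f_{u',\rho'}-f_{u,\rho})\ge0$ whenever $u'-u$ has bounded support, $\rho'\ge0$ and $\rho'-\rho\in L^1\cap L^\infty$.

**Corollary 4.** *Assume (A), either (R) or (G), and $N\le N_*$. In every ground state, $u$ is planar and $\rho=\mathcal Du$. If $u$ is not constant and has normal $\nu$, the surfactant mass per unit area of interface is exactly $2\lambda\int J(h)|h\cdot\nu|\,dh$, independently of $W$.*

*Proof.* Varying $\rho$ alone gives $\rho=\mathcal Du$. Testing with $(u',\mathcal Du')$ then shows that $u$ is a minimizer of (1.1) with potential $W/(4\lambda)$. So $u$ is planar by Theorem 1. Finally, $\int|U(z+t)-U(z)|\,dz=2|t|$ for every profile $U$. ∎

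The case of a prescribed surfactant mass below this value is not covered.
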